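# Contact Geometry, Homotopy Spheres and Symplectic Fillings

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that every homotopy sphere of odd dimension at least 7, whether or not it bounds a parallelizable manifold, carries a strongly symplectically fillable contact structure in each homotopy class of almost contact structures. The same holds for all closed simply connected almost contact manifolds in these dimensions, and for homotopy real projective spaces. For homotopy spheres with vanishing $\alpha$-invariant the filling can be chosen exact. The proofs rest on a surgery theorem: in dimension $2n\ge 8$, Liouville structures extend over almost complex handles of every index up to $2n-3$.

## 0. Introduction

Ever since exotic spheres were found, geometers have asked which features of the round sphere survive a change of smooth structure. In odd dimensions the round sphere is Sasakian, and this feature survives on the subgroup $bP_{2n}\subset\Theta_{2n-1}$ of boundaries of parallelizable manifolds. Using Brieskorn's links, Boyer, Galicki and Nakamaye [BGN] gave these spheres Sasakian metrics of positive Ricci curvature, with infinitely many underlying contact structures. Liu, Sano and Tasin [LST] later obtained Sasaki–Einstein metrics on all of them. Outside $bP_{2n}$ no Sasakian structure is known, although some of these spheres have recently been given positive curvature by other means [HLY].

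The contact structure underlying a Sasakian structure is strongly fillable [NP]. A more basic question is therefore whether a sphere outside $bP_{2n}$ has any fillable contact structure. The general existence theorem of Borman, Eliashberg and Murphy [BEM] produces overtwisted structures, which are never fillable. For Stein fillings the answer is almost always negative. By work of Bowden, Crowley and Stipsicz [BCS], completed in [BHS] and [BS], a homotopy sphere of dimension other than 23 is Stein fillable only if it lies in $bP_{2n}$. Even on the standard $S^{8k-1}$, $k\geq2$, some almost contact classes contain no Stein fillable structure [BCS].

For symplectic fillings we find the opposite answer.

**Theorem A:** *Let $\Sigma^{2n-1}$ be a homotopy sphere, $n\ge4$. Every homotopy class of almost contact structures on $\Sigma$ contains a strongly fillable contact structure. If $\alpha(\Sigma)=0$, it contains a Liouville fillable one.*

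Here $\alpha$ is the $KO$-valued Dirac index, which vanishes unless $2n-1\equiv1 \pmod 8$. The first assertion is a special case of a general existence theorem.

**Theorem B:** *On a closed simply connected manifold of dimension $2n-1\ge7$, every almost contact structure is homotopic to a strongly fillable, hence tight, contact structure. The filling can be chosen Liouville if $c_1$ is primitive, or if $c_1=0$ and $2n-1\not\equiv1\pmod 8$.*

Positive Sasakian structures were constructed in [BGN] on certain homotopy projective spaces. Fillable contact structures exist on all of them.

**Theorem C:** *Let $n\ge4$. Every closed smooth manifold homotopy equivalent to $\mathbb{RP}^{2n-1}$ is almost contact, and each of its almost contact classes contains a strongly fillable contact structure.*

These results depend on the following extension of Eliashberg's handle attachment theorem [CE], which applies to indices at most $n$.

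**Theorem D:** *Let $(C,J)$ be a compact almost complex bordism of dimension $2n\geq 8$ whose incoming boundary is a contact manifold $(M_0,\xi_0)$, possibly empty. Suppose that $C$ is built on $M_0$ from handles of index at most $2n-3$. Then $C$ is a Liouville bordism with concave end $(M_0,\xi_0)$, for a symplectic form homotopic to $J$ relative to $M_0$.*

Liouville domains with homology above the middle dimension go back to McDuff [McD]; see also [MNW]. Theorem D shows that they are abundant. To prove it we place the attaching sphere inside an overtwisted contact submanifold of codimension two, using a theorem of Casals, Pancholi and Presas [CPP]. We attach the handle to that submanifold by a theorem of Eliashberg and Murphy [EM], and thicken the result by a small disc. The gluing itself is elementary, and we claim no novelty for it.

The passage from surgery in codimension three to bordism follows the argument of Gromov and Lawson [GL] for scalar curvature and its adaptation to Stein fillings in [BCS]. For strong fillings we also need a substitute for one handle of index $2n-2$. We build it from a Sasakian nilmanifold, in the spirit of Gay's handles along transverse knots [Ga].

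We do not construct Sasakian structures or metrics of positive Ricci curvature outside $bP_{2n}$. Theorem A shows that strong fillability cannot obstruct the former. We also leave open whether a sphere with $\alpha\ne0$ can be Liouville fillable.

## 1. Almost Contact Structures and Fillings

Manifolds are oriented and contact structures are cooriented. An *almost contact structure* on $M^{2n-1}$ is a complex structure on $\mathbb R\oplus TM$. A contact structure determines one up to a contractible choice, just as a symplectic form determines an almost complex structure. A *complex bordism* carries a stable complex structure extending those of its ends. It is *almost complex* if this structure is defined on the tangent bundle itself and restricts to the given almost contact structures.

A compact symplectic manifold $(W,\omega)$ is a *strong filling* of $(M,\xi)$ if $\partial W=M$ and near $M$ there is a primitive $\lambda$ of $\omega$ such that $\xi=\ker\lambda|_M$ and the Liouville field $Z$, defined by $\iota_Z\omega=\lambda$, points outward. It is a *Liouville filling* if the primitive is global. A *Liouville bordism* has a global primitive whose Liouville field points inward along the incoming (concave) end and outward along the outgoing (convex) end.

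By rescaling and adding pieces of symplectizations, we can prescribe the contact form on the concave end, and prescribe it up to a constant factor on the convex end. Hence Liouville bordisms can be composed, and attaching one to a strong filling gives a strong filling.

The map $J\mapsto Je_1$ gives a fibration
$$SO(2n-2)/U(n-1)\longrightarrow SO(2n)/U(n)\longrightarrow S^{2n-2}.\tag{1.1}$$
So a complex structure on a bundle $F\oplus\mathbb R^2$ of rank $2n$ can be deformed to the form $J_F\oplus i$ over cells of dimension at most $2n-3$, relative to a subcomplex where it already has this form. In the same way, every stable complex structure on a closed odd dimensional manifold comes from an almost contact structure.

We shall use three $h$-principles.

**Theorem 1.2** [BEM]: *Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure.*

A *formal isocontact embedding* $(N,\xi_N)\to(M,\xi)$ is an embedding $e$ together with a homotopy of bundle monomorphisms over $e$, from $de$ to a map $F$ such that $F^{-1}(\xi)=\xi_N$ and $F|_{\xi_N}$ is conformally symplectic.

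**Theorem 1.3** [CPP]: *If $N$ is closed and $\dim M=\dim N+2\ge5$, every formal isocontact embedding can be deformed, through formal isocontact embeddings, to an isocontact embedding.*

**Theorem 1.4** [EM, Theorem 1.1]: *Let $(V,J)$ be a connected almost complex bordism of dimension at least 6 between nonempty contact manifolds, the incoming one being overtwisted. Then $V$ is a Liouville bordism between these contact manifolds, for a symplectic form homotopic to $J$ relative to the boundary.*

The first two theorems combine as follows. Write $(\sqrt\rho,\varphi)$ for polar coordinates on $D^2$.

**Lemma 1.5:** *Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1\ge7$, and let $N\times D^2\subset M$ be a codimension zero embedding with $N$ closed and connected. After an isotopy of the embedding, $\xi$ has a contact form $\eta$ which near $N=N\times0$ is*
$$\eta=\eta_N+\rho\,d\varphi ,$$
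*where $\eta_N$ defines an overtwisted contact structure $\xi_N$ on $N$.*

**Proof:** Along $N$ we have $\mathbb R\oplus TM=(\mathbb R\oplus TN)\oplus\mathbb R^2$. Since $\dim N=2n-3$, the complex structure defined by $\xi$ on this bundle is homotopic to some $J_N\oplus i$, by (1.1). By Theorem 1.2 we may assume that $J_N$ comes from an overtwisted structure $\xi_N$.

As $SO(2n)/U(n)=SO(2n-1)/U(n-1)$, the homotopy is induced by a path of automorphisms of $TM|_N$ starting at the identity. Composing this path with $TN\subset TM|_N$ makes the inclusion a formal isocontact embedding. By Theorem 1.3 we can isotope it to an isocontact embedding. The given normal framing trivializes the symplectic normal bundle, and the contact neighbourhood theorem [Ge, Theorem 2.5.15] gives the normal form. ∎

The next lemma lets us control almost contact classes, and not just their stabilizations.

**Lemma 1.6:** *Let $C^{2m}$, $m\geq3$, be a connected complex bordism between almost contact manifolds. After connected sum with copies of $S^3\times S^{2m-3}$ or $S^4\times S^{2m-4}$, with their bounding stable framings, its stable structure is induced by an almost complex bordism structure.*

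**Proof:** Since $U/U(m)$ is $2m$-connected, the stable complex tangent bundle reduces to a complex bundle $E$ of rank $m$ which equals $TC$ over $\partial C$. Then $E_{\mathbb R}$ and $TC$ are two reductions of one stable bundle to rank $2m$.

The space $SO/SO(2m)$ is $(2m-1)$-connected, and its $\pi_{2m}\cong\mathbb Z$ is generated by the class of $TS^{2m}$, of Euler number 2. So the only obstruction to identifying the two reductions relative to $\partial C$ is half the difference of their Euler numbers, taken relative to the normal field of $\partial C$. The two connected sums leave the Euler number of $E$ unchanged, and change that of $TC$ by $-2$ and $+2$ respectively. ∎

## 2. Handles above the Middle Dimension

**Proof of Theorem D:** We proceed one handle at a time, extending each homotopy of $J$ over the remaining handles. Handles of index at most $n$ are covered by Eliashberg's theorem [CE, Theorem 13.1]. So let $C$ consist of a collar $M\times[\frac12,1]$ on a contact manifold $(M,\xi)$ and one handle of index $k$, where $n<k\le2n-3$.

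Put $j=2n-2-k\ge1$, and write the attaching region as $S^{k-1}\times D^j\times D^2$. Inside $D^j\times D^2$ choose an unknotted sphere $S^j$ which contains a small concentric disc $D^j_0\times0$. Frame its normal bundle so as to extend the product framing along that disc. Then
$$N=S^{k-1}\times S^j\subset M$$
is a closed connected framed submanifold of codimension two.

Let $V^{2n-2}$ be obtained from $N\times[0,1]$ by attaching a $k$-handle along $S^{k-1}\times D^j_0$. It is a connected bordism from $N$ to $S^{2n-3}$. The product $V\times D^2$ consists of a collar on $N\times D^2$ and a thinner copy of the given handle. Therefore
$$C\cong \big(M\times[\tfrac12,1]\big)\cup_{N\times D^2}\big(V\times D^2\big).\tag{2.1}$$

Isotope $N\times D^2$ as in Lemma 1.5. Deform $J$ so that on the collar, with coordinate $s$, it is compatible with $d(s\eta)$, and so that along $N\times\{1\}$ it respects the splitting $TV\oplus\mathbb R^2$. Up to homotopy, the pair $(V,N)$ has a single cell, of dimension $k\le2n-3$. By (1.1) we can deform $J$ relative to the collar so that $J=J_V\oplus i$ along $V\times0$.

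By Theorem 1.2, the outgoing end of $V$ has a contact structure in the class induced by $J_V$. The incoming end is overtwisted and $\dim V\geq6$, so Theorem 1.4 gives a Liouville form $\lambda_V$ on $V$. We may assume that $\lambda_V=s\eta_N$, with $s\geq1$, in a collar of $N$.

For $z\in\mathbb C$ put $t=|z|^2$ and $\varphi=\arg z$. Choose a small $t_1>0$ and define
$$\lambda=s\eta\ \text{ on } M\times[\tfrac12,1],\qquad \lambda=\lambda_V+t\,d\varphi\ \text{ on } V\times\{t\le t_1\}.$$
Under the substitution $t=s\rho$, both forms equal $s\eta_N+t\,d\varphi$ near the gluing region. Thus $\lambda$ is a smooth form on (2.1), and $d\lambda$ is symplectic.

The Liouville field on the second piece is $Z_V+t\partial_t$. It points outward along $\{t=t_1\}$ and along the outgoing end of $V$. On the first piece the Liouville field points outward along $\{s=1\}$. It is therefore outward transverse to every face of the outgoing boundary, and it remains so when the corners are rounded.

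Finally, $d\lambda$ is compatible with $J$ on the collar, and along $V\times0$ it is homotopic to $J_V\oplus i$ relative to $N$. Since $C$ deformation retracts onto the union of these two sets, $d\lambda$ is homotopic to $J$ relative to the collar. ∎

**Remark 2.2:** For $k=2n-2$ the manifold $V$ would have a component with no outgoing end. Stokes' theorem forbids a Liouville form with concave boundary on such a component.

## 3. Liouville Fillings of Homotopy Spheres

Let $B$ be a connected CW complex with finite skeleta, and let $\Lambda$ be a complex line bundle on $B$. For a stably complex manifold $X$, write $\det X$ for the determinant of its stable tangent bundle. A *$\Lambda$-structure* on $X$ is a map $f:X\to B$ together with an isomorphism $\det X\cong f^*\Lambda$.

Equivalently, $TX$ is stably identified with the sum of $f^*\Lambda$ and an $SU$-bundle, so these structures are classified by $B\times BSU$. We denote their bordism groups by $\Omega_*(B,\Lambda)$. A map is *2-connected* if it is bijective on $\pi_1$ and surjective on $\pi_2$.

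**Proposition 3.1:** *Let $M^{2n-1}$, $n\geq4$, be a closed connected almost contact manifold with a $\Lambda$-structure for which $f:M\to B$ is 2-connected. Suppose that $M$ is $\Lambda$-bordant to a contact manifold $(M_0,\xi_0)$, possibly empty or disconnected. Then some $\Lambda$-bordism from $M_0$ to $M$ is a Liouville bordism from $\xi_0$ to a contact structure in the given almost contact class.*

**Proof:** Let $C$ be a $\Lambda$-bordism. By surgery in its interior below the middle dimension [Kr], we may assume that $C$ is connected and that $C\to B\times BSU$ is bijective on $\pi_1$ and $\pi_2$. Since $BSU$ is 3-connected, the pair $(C,M)$ is then 2-connected.

Lemma 1.6 makes $C$ an almost complex bordism. The summands it adds are stably framed and 2-connected, so the preceding properties persist. By [Wa, Theorem 3], $C$ is built on $M$ from handles of index at least 3. Dually, it is built on $M_0$ from handles of index at most $2n-3$, and Theorem D applies. ∎

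We recall some facts about bordism. The groups $\Omega^U_*$ and $\Omega_*^U(\mathbb{CP}^\infty)$ vanish in odd degrees. The group $\Omega^{SU}_{2n-1}$ is finite, and vanishes unless $2n-1\equiv1\pmod8$ [St]. An $SU$-manifold bounds if and only if its Chern numbers and $KO$-characteristic numbers vanish [ABP].

**Proposition 3.2:** *The assertions about Liouville fillings in Theorems A and B hold.*

**Proof:** We apply Proposition 3.1 with $M_0=\emptyset$. Let $M$ be simply connected.

If $c_1$ is primitive, its classifying map $M\to\mathbb{CP}^\infty$ is 2-connected, and
$$\Omega_{2n-1}(\mathbb{CP}^\infty,\mathcal O(1))=\Omega^U_{2n-1}=0 .$$
If $c_1=0$, take $B$ to be a point. It then suffices that $M$ bound an $SU$-manifold, which is automatic when $2n-1\not\equiv1\pmod8$.

Now let $\Sigma$ be a homotopy sphere with any almost contact structure. Its stable complex tangent bundle is trivial, because $\pi_{2n-1}(BU)=0$. The only $KO$-characteristic number which can be nonzero is the one given by the class $1$, and this is $\alpha(\Sigma)$. So $\Sigma$ bounds an $SU$-manifold when $\alpha(\Sigma)=0$. ∎

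## 4. Attaching a Negative Disc Bundle

We get around Remark 2.2 by giving up exactness in the interior.

**Lemma 4.1:** *Let $(W,\omega)$ be a strong filling of $(M,\xi)$, and let $N\subset M$ have the normal form of Lemma 1.5. Suppose that the Poincaré dual of $N$ extends to a class in $H^2(W;\mathbb R)$.*

*Let $(V,\omega_V)$ be a compact symplectic manifold with boundary $N$. Let $E\to V$ be a Hermitian line bundle whose circle bundle has a connection form $\theta_1$ with $d\theta_1=\omega_V$. Suppose that $E$ is trivialized over a collar $N\times[1,1+\delta)$, with coordinate $y$, and that $\theta_1=d\varphi+y\eta_N$ there.*

*Then for all large integers $K$, the manifold*
$$W\cup_{N\times D^2}D(E^K)$$
*is a strong filling of its boundary. Its almost complex structure is homotopic to the one given by $\omega$ on $W$ and by $TV\oplus E^K$ along $V$.*

**Proof:** We may assume that $\omega=d(s\eta)$, with $s\le1$, in a collar of $M$. Extend $V$, $E$ and $\theta_1$ over the end $N\times(0,1]$ by the same formulas. Let $\theta$ be the induced connection form of $E^K$. Then $d\theta=K\omega_V$, and $\theta=d\varphi+Ky\eta_N$ over the end.

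Let $t$ be the squared norm on $E^K$, and put $\epsilon=1/K$. The form
$$\Omega=\omega_V+d(t\theta)=(1+Kt)\,\omega_V+dt\wedge\theta$$
is smooth and symplectic on the total space of $E^K$. Off the zero section it has the primitive $(t+\epsilon)\theta$, whose Liouville field is the vertical field $(t+\epsilon)\partial_t$. Over the end introduce the coordinate $s=(1+Kt)y$. There
$$(t+\epsilon)\theta=s\eta_N+t\,d\varphi+\epsilon\, d\varphi,\qquad \Omega=d(s\eta_N+t\,d\varphi).\tag{4.2}$$

Fix a small $t_1>0$, independent of $K$. Let $H$ be the set $\{t\le t_1\}$ with the part $\{s<1\}$ of the end removed. It is diffeomorphic to $D(E^K)$. By (4.2), the substitution $t=s\rho$ glues $(H,\Omega)$ symplectically to $(W,\omega)$ along $\{s=1,\ t\le t_1\}$.

It remains to absorb the term $\epsilon\,d\varphi$ in the primitive. On $M\setminus N$ let $\gamma=\chi(\rho)d\varphi$, where $\chi=1$ near $[0,t_1]$ and $\chi$ is supported where the normal form holds. Then $d\gamma$ extends by zero across $N$ and represents a multiple of the Poincaré dual of $N$. By hypothesis it extends to a closed form $F$ on $W$, which we take to be pulled back from $M$ on a collar.

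Replace $\omega$ by $\omega+\epsilon F$. This form is symplectic for large $K$, and it is unchanged near the gluing region. On the collar of $M\setminus N$ it has the primitive $s\eta+\epsilon\gamma$, which matches $(t+\epsilon)\theta$ by (4.2). So we have a primitive near the whole new boundary.

Its Liouville field points outward along the face $\{t=t_1\}$ of $H$. Along the compact face $M\setminus\{\rho<t_1\}$ it converges to the Liouville field of $s\eta$ as $K\to\infty$, so it points outward there too when $K$ is large. Now round the corner. The description of the almost complex structure follows from the formula for $\Omega$ and the path of forms $\omega+\epsilon' F$, $0\le\epsilon'\le\epsilon$. ∎

We shall also use the closed version of this construction. Let $T$ be a flat torus $\mathbb C^{n-1}/L(\mathbb Z+i\mathbb Z)^{n-1}$ with $L^2\in2\pi\mathbb Z$. It has a line bundle $E$ with $d\theta_1$ equal to the standard symplectic form. The circle bundle $Y_K$ of $E^K$ is a Heisenberg nilmanifold with its Sasakian contact structure, and $(D(E^K),\Omega)$ is a strong filling of it. Since $\det D(E^K)$ is the pullback of $E^K$, the tautological section gives $Y_K$ an $SU$-structure.

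## 5. Strong Fillings

For strong fillings the bordism need not respect the isomorphism $\det\cong f^*\Lambda$.

**Theorem 5.1:** *Let $M^{2n-1}$, $n\geq4$, be a closed connected almost contact manifold with a $\Lambda$-structure for which $f:M\to B$ is 2-connected. Suppose that*
$$[M,f]=[M_0,f_0]\in\Omega^U_{2n-1}(B),$$
*where $M_0$ is a contact manifold, possibly empty, with a strong filling $W_0$ over which $f_0^*c_1(\Lambda)$ extends in real cohomology. Then the almost contact class of $M$ contains a strongly fillable contact structure.*

**Proof:** *Step 1: Filling a stabilization of $M$.* Let $D$ be the disc bundle of $\mathcal O(-1)\oplus\mathbb C^{n-2}$ over $\mathbb{CP}^1$, and let $V_1$ be a fibre. Then $c_1(D)$ evaluates to 1 on $\mathbb{CP}^1$, so it is Poincaré dual to $V_1$. The boundary connected sum $C_1=(M\times I)\,\natural\,D$, formed away from $V_1$, is an almost complex bordism from $M$ to $M_1=M\#\partial D$. Extend $f$ over $C_1$ so that it is constant on $D$.

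The line bundle
$$\mathcal L=\det\otimes f^*\Lambda^{-1}$$
has a section $\sigma$ over $C_1$ which extends the given trivialization on $M$ and vanishes exactly on $V_1$, transversely and positively. In particular $c_1(\mathcal L)|_{M_1}$ is dual to the sphere $N=\partial V_1\cong S^{2n-3}$.

Join $C_1$ to a complex bordism over $B$ from $M_0$ to $M$. The same formula defines $\mathcal L$ on the union. The pair $(f,\mathcal L)$ maps the union to $B\times\mathbb{CP}^\infty$ and gives it a $(\Lambda\otimes\mathcal O(1))$-structure. On $M_1$ this map is 2-connected, since $\mathcal L$ is trivial on $M$ and has degree one on a generator of $\pi_2(\partial D)$.

Proposition 3.1 now gives a Liouville bordism over $B\times \mathbb{CP}^\infty$ from $M_0$ to $M_1$. Attaching it to $W_0$ gives a strong filling $W_1$ of $M_1$. The class $f^*c_1(\Lambda)$ extends over $W_1$ in real cohomology, by hypothesis and Mayer–Vietoris. The class $c_1(M_1)$ extends as well. Hence so does their difference, the dual of $N$.

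*Step 2: Attaching a disc bundle along $N$.* Apply Lemma 1.5 to $N$, with the coorientation given by $\sigma$. Reverse $C_1$ to obtain a complex bordism $C_1^-$ from $M_1$ to $M$. This changes neither $\mathcal L$ nor $\sigma$. The normal bundle of $V_1$ in $C_1^-$ is trivial, so $V_1$ inherits a stable complex structure which extends that of its incoming boundary $(N,\xi_N)$.

Form the interior connected sum of $V_1$ with the unit ball of $\mathbb C^{n-1}$. This is a complex bordism from $(N,\xi_N)$ to the standard contact sphere. By Lemma 1.6 it becomes almost complex after connected sum with a manifold $X$ which is a connected sum of products of spheres. By Theorem 1.4 it then carries a Liouville form $\lambda_V$. We arrange that $\lambda_V$ restricts to $\eta_N$ on the concave end, and to the standard form of a round sphere of some radius $R$ on the convex end.

Choose $T$ large enough to contain a ball of radius $R$, and glue the complement of this ball to the convex end. The result is a compact symplectic manifold
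$$V=V_1\#Q,\qquad Q=X\#T .$$
Trivialize $E$ over the ball so that $\theta_1$ is the sum of $d\varphi$ and the standard Liouville form. Then $E$ extends over $V$, with connection form $d\varphi+\lambda_V$ on the Liouville part. Lemma 4.1 shows that, for large $K$,
$$W_2=W_1\cup D(E^K|_V)$$
is a strong filling of a contact manifold $M_2$.

*Step 3: The bordism class of $M_2$.* Regard $E$ also as a bundle on the $SU$-manifold $Q$, trivial on the summand $X$. Form the connected sum of pairs
$$(\widehat C,V)=(C_1^-,V_1)\,\#\,\big(D(E^K|_Q),Q\big).$$
It is a complex bordism from $M_1$ to $M\sqcup S(E^K|_Q)$, and $f$ extends over it by a constant on the new summand.

We have $\det D(E^K|_Q)=E^K$, and the tautological section vanishes exactly on $Q$, transversely and positively. In the charts used for the connected sum, we may take both this section and $\sigma$ to be the normal coordinate $z$. So they glue to a section of $\det\widehat C\otimes f^*\Lambda^{-1}$ whose zero set is $V$.

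The union of a collar of $M_1$ and a tubular neighbourhood of $V$ in $\widehat C$ is, with its stable complex structure, the bordism from $M_1$ to $M_2$ attached in Step 2. On the rest of $\widehat C$ our section has no zeros, so it defines a $\Lambda$-structure there. Therefore
$$[M_2]=[M]+[S(E^K|_Q)]=[M]+[Y_K]\quad\text{in }\Omega_{2n-1}(B,\Lambda).$$
The second equality holds because $X$ is a framed boundary, so that $(Q,E^K)$ is $SU$-bordant to $(T,E^K)$.

The class $[Y_K]$ comes from the finite group $\Omega^{SU}_{2n-1}$, so $r[Y_K]=0$ for some $r\ge1$. Thus $M$ is $\Lambda$-bordant to the disjoint union of $M_2$ and $r-1$ copies of $Y_K$. This union is strongly fillable, and a second application of Proposition 3.1 finishes the proof. ∎

**Proof of Theorems A and B:** Let $M$ be simply connected, so that $H^2(M;\mathbb Z)=\operatorname{Hom}(\pi_2M,\mathbb Z)$. If $c_1=0$, let $B$ be a point. Otherwise write $c_1=d\cdot a$ with $a$ primitive, let $f:M\to B=\mathbb{CP}^\infty$ classify $a$, and put $\Lambda=\mathcal O(d)$.

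In both cases $f$ is 2-connected and $\Omega^U_{2n-1}(B)=0$. So Theorem 5.1 applies with $M_0=\emptyset$. The remaining assertions are Proposition 3.2. ∎

**Corollary 5.2:** *Every homotopy sphere of dimension $4m-1\ge7$ carries infinitely many pairwise non-isomorphic Liouville fillable contact structures.*

**Proof:** In these dimensions $\alpha=0$. The almost contact classes form the infinite set $\pi_{4m-1}(SO(4m)/U(2m))$; see [BGN, §6]. By Theorem A each class contains a Liouville fillable structure.

An orientation preserving diffeomorphism of a homotopy sphere is isotopic to one supported in a disc. Hence the mapping class group is a quotient of the finite group $\pi_0\mathrm{Diff}(D^{4m-1},\partial)\cong\Theta_{4m}$ [Ce]. It therefore has infinitely many orbits on the set of almost contact classes. ∎

## 6. Homotopy Projective Spaces

Here the manifold $M_0$ of Theorem 5.1 is not empty, and we take it to be Sasakian.

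**Proposition 6.1:** *Let $M^{2n-1}$, $n\geq4$, be a closed connected almost contact manifold with $\pi_1(M)\cong\mathbb Z_m$ and $\pi_2(M)=0$. Then its almost contact class contains a strongly fillable contact structure.*

**Proof:** Realize $B=K(\mathbb Z_m,1)$ as the circle bundle of $\mathcal O(-m)$ over $\mathbb{CP}^\infty$. The classifying map $f:M\to B$ is 3-connected, so $\det M\cong f^*\Lambda$ for some $\Lambda$. As $H^2(B;\mathbb R)=0$, the extension hypothesis of Theorem 5.1 is automatic. It suffices to represent every element of the finite group $\Omega^U_{2n-1}(B)$ by a strongly fillable contact manifold.

Since $\Omega^U_{2n-1}(\mathbb{CP}^\infty)=0$, the Gysin homomorphism
$$\Omega^U_{2n-2}(\mathbb{CP}^\infty)\longrightarrow\Omega^U_{2n-1}(B),\qquad [Z,A]\longmapsto[S(A^{-m})],$$
is onto. Its source is generated by the pairs $(Z,A)=(Y\times\mathbb{CP}^j,\mathcal O(1))$ with $Y$ a projective manifold, and its elements are determined by their characteristic numbers [St].

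Let $H$ be an ample line bundle on $Z$. The characteristic numbers of $(Z,A\otimes H^i)$ are polynomials in $i$ of degree less than $n$. So $[Z,A]$ is an integral combination of the classes $[Z,A\otimes H^i]$ with $1\le i\le n$, and these line bundles are ample.

For an ample bundle $A'$, the manifold $S((A')^{-m})$ is Sasakian and is strongly filled by its disc bundle. Such manifolds therefore generate $\Omega^U_{2n-1}(B)$. Because the group is finite, each element is represented by a disjoint union of them. ∎

**Proof of Theorem C:** Let $M$ be homotopy equivalent to $\mathbb{RP}^{2n-1}$. The group $\widetilde{KO}(M)$ is generated by the nontrivial real line bundle. Since $M$ is orientable, its stable tangent bundle is an even multiple of this generator, and so is complex. Thus $M$ is almost contact, and Proposition 6.1 applies to each of its almost contact classes. ∎
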